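\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\g}{\gamma}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Minimal planar domains and the conformal angle\\ of their horizontal sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2004, Meeks, P\'erez and Ros showed that a properly embedded minimal
planar domain in $\R^3$ with infinitely many ends has two limit ends and
bounded curvature. They later deduced, by integrating the Shiffman Jacobi
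function through the Korteweg-de Vries hierarchy, that such a surface is one
of the Riemann minimal examples. We give a short and elementary proof of this
last theorem. To two points of the surface at the same height we attach the
conformal angle of the horizontal section that joins them. This angle obeys a
maximum principle, which forces it to vanish, and so the sections are circles
and lines. The argument uses no integrable systems, Jacobi functions or moduli
spaces, and it does not need the classification of the periodic examples.

\vspace{.1cm}\noindent{\it Mathematics Subject Classification:}
Primary 53A10, Secondary 35B50.

\vspace{.1cm}\noindent{\it Key words and phrases:} Minimal surface, planar
domain, Riemann minimal example, conformal angle, two-point maximum principle.
\end{abstract}

\section{Introduction.}

The minimal surfaces known in the eighteenth century were the plane, the
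catenoid and the helicoid. Each is properly embedded in $\R^3$, and each is a
{\it planar domain}, that is, a connected non-compact surface of genus zero.
Further examples of this kind appeared in a posthumous memoir of
Riemann~\cite{ri}, who determined the minimal surfaces swept out by circles in
parallel planes. Apart from the catenoid, he found a one-parameter family
$\{\cR_h\}_{h>0}$ of singly periodic, properly embedded planar domains with
infinitely many ends, now called the {\it Riemann minimal examples}. The
purpose of this paper is to give a simple proof of the following theorem.

\begin{theorem}[Meeks, P\'erez, Ros~\cite{mpr6}]
\label{main}
Let $M\subset\R^3$ be a connected, properly embedded minimal surface of genus
zero with infinitely many ends. Then $M$ differs from some $\cR_h$ by a rigid
motion and a homothety.
\end{theorem}

The case of finitely many ends was settled by Collin~\cite{col}, L\'opez and
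Ros~\cite{lr}, and Meeks and Rosenberg~\cite{mr}. With their work,
Theorem~\ref{main} yields the complete list.

\begin{theorem}
\label{class}
The properly embedded minimal planar domains in $\R^3$ are the planes, the
helicoids, the catenoids and the surfaces similar to a Riemann minimal example.
\end{theorem}

The starting point of~\cite{mpr6} is a description of $M$ obtained a decade
earlier in~\cite{ckmr,mpr3,mpr4}: after a rotation, $M$ has two limit ends,
its other ends are asymptotic to horizontal planes, and its Gaussian curvature
is bounded. These results, which depend on Colding-Minicozzi theory~\cite{cm},
are also our starting point. They are stated in Theorem~\ref{known} and are
not reproved here. In view of Riemann's work, what remains is the following
statement.

\begin{assertion}
\label{ass}
With $M$ in this position, its compact horizontal sections are circles.
\end{assertion}

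To our knowledge the only proof of this in the literature is the original
one, surveyed in~\cite{mp,pe}. It is built on the function introduced by
Shiffman~\cite{sh}, a Jacobi function that measures how the curvature of a
horizontal section varies along the section. Meeks, P\'erez and Ros show that
the bounded Jacobi functions on $M$ form a space of finite dimension, and infer
that the Gauss map gives an algebro-geometric potential of the KdV equation.
This lets them integrate the Shiffman function to a holomorphic deformation.
They then solve an extremal problem in a compact moduli space, which reduces
the question to the periodic case~\cite{mpr1}.

We replace all of this by a maximum principle on the single surface $M$. Let
$s\mapsto\g(t,s)\in\C$ parameterize the section at height $t$, with $t+is$ a
conformal coordinate on $M$, and consider
\[
\theta(t,a,b)=\arg\frac{\g_s(t,a)\,\g_s(t,b)}{\bigl(\g(t,a)-\g(t,b)\bigr)^2}.
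\]
This makes sense because $M$ is embedded. It vanishes for all $a,b$ only if
the section is a circle or a line. It is also invariant under M\"obius
transformations of $\C$, so it is smooth across the planar ends. The main
point is a short computation (Proposition~\ref{pde}), which shows that
\[
\bigl(\partial_t^2+(\partial_a+\partial_b)^2\bigr)\theta
\qquad\mbox{and}\qquad
\bigl(\partial_t^2+(\partial_a-\partial_b)^2\bigr)\theta
\]
are multiples of $\sin\theta$ by factors of opposite signs. It follows that
$\max_{a,b}|\theta|$ is a convex function of the height. The curvature bound
makes this function constant, and the strong maximum principle makes it zero.

The function $\theta$ is a real-valued lift of the {\it conformal angle} of
Doyle and Schramm, which is the argument of the infinitesimal cross ratio of
Langevin and O'Hara; see~\cite{lo,oh}. The Shiffman function is its leading
term as $b\to a$ (Remark~\ref{shiff}). Maximum principles for functions of
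two points are a well-known way of exploiting embeddedness, as in the work of
Huisken~\cite{hu}, Andrews~\cite{an} and Brendle~\cite{br}. Degenerate elliptic
operators on products of minimal surfaces also underlie Neel's coupling of
Brownian motions~\cite{ne}, and Tkachev~\cite{tk} has recently applied a
different maximum principle to the convex hulls of horizontal sections. We
have not found the equations for $\theta$ in earlier work.

Section~\ref{secred} states the results that we quote and recalls the conformal
model of $M$. In Section~\ref{secangle} we define $\theta$, derive its
equations and bound it by the total curvature of the section. The maximum
principle is proved in Section~\ref{secmax}, and Section~\ref{secproof}
completes the proofs of Assertion~\ref{ass} and of the two theorems.

\section{Reduction to a punctured cylinder.}
\label{secred}

\subsection{The results that we quote.}

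The first is Riemann's characterization of his examples~\cite{ri}; a modern
account is in Section~4 of~\cite{mp}.

\begin{theorem}
\label{riemann}
A minimal annulus in $\R^3$ that is foliated by circles in horizontal planes
is contained in a catenoid or in a surface similar to some $\cR_h$.
\end{theorem}

The second collects the earlier work mentioned in the introduction. A
{\it limit end} is a non-isolated point of the space of ends.

\begin{theorem}
\label{known}
Let $M$ be as in Theorem~\ref{main}. After a rotation, the following hold.
\begin{enumerate}
\item $M$ has exactly two limit ends.
\item There are horizontal planes $P_j$, $j\in\Z$, with heights increasing
from $-\infty$ to $+\infty$, each meeting $M$ transversely in a compact set.
The part of $M$ between $P_j$ and $P_{j+1}$ is the union of a compact set and
one annular end of finite total curvature, asymptotic to a horizontal plane.
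These annular ends are all the non-limit ends of $M$.
\item The Gaussian curvature $K$ of $M$ is bounded.
\end{enumerate}
\end{theorem}

In item~1, there are at most two limit ends by Theorem~1.1 of Collin, Kusner,
Meeks and Rosenberg~\cite{ckmr}, and a single one is excluded by Theorem~1
of~\cite{mpr4}. Item~2 is Theorem~3.5 of~\cite{ckmr}, together with Collin's
theorem~\cite{col} that the annular ends of $M$ have finite total curvature.
Item~3 is Theorem~5 of~\cite{mpr3}, applied to a constant sequence of surfaces.

\subsection{The conformal model.}

From now on, $M$ is a surface as in Theorem~\ref{known}. We identify $\R^3$
with $\C\times\R$, and write $z=t+is$ for the coordinate on the cylinder
$\cC=\C/2\pi i\Z$. The next lemma is standard (compare~\cite{mpr3,mpr6}), and we
include its proof for completeness.

\begin{lemma}
\label{model}
After a homothety and a translation, $M$ has a conformal parameterization
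$(\g,t)\colon\cC-E\to\C\times\R$ with the following properties.
\begin{enumerate}
\item $E$ is a closed discrete set. Its points have distinct heights, and
these heights are unbounded above and below.
\item The stereographic projection $g$ of the Gauss map $N$ is meromorphic on
$\cC$. Its zeros and poles are the points of $E$, and they have order two.
\item $\g$ extends to a smooth map $\cC\to\C\cup\{\infty\}$, and each
$\g(t,\cdot)$ is a regular Jordan curve in the Riemann sphere.
\end{enumerate}
\end{lemma}

\begin{proof}
Each annular end is conformally a punctured disk. Filling in the set $E$ of
punctures gives a Riemann surface of genus zero with two ends, which is
therefore of the form $\{t_-<t<t_+\}\subset\cC$. By item~2 of
Theorem~\ref{known}, the height $x_3$ extends to a proper harmonic function on
it. The maximum principle places each point of $E$ strictly between two
consecutive planes $P_j$, which gives item~1. We may assume that
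$x_3\to\pm\infty$ as $t\to t_\pm$. The mean of $x_3$ over the circle $\Re z=t$
is an affine function $\lambda t+\mu$, so $t_\pm=\pm\infty$ and $\lambda>0$.
By B\^ocher's theorem at the two ends of $\cC$, the harmonic function
$x_3-\lambda t$ is bounded, hence constant. Thus we can normalize $x_3=t$.

The Weierstrass representation~\cite{os} now reads
\begin{equation}
\label{weier}
d\g=\tfrac12\bigl(\,\overline{g^{-1}dz}-g\,dz\bigr),
\end{equation}
and $g\neq0,\infty$ on $\cC-E$ since $dz$ has no zeros. At an embedded end of
finite total curvature, $g$ is meromorphic and the $\C^3$-valued Weierstrass
form has a pole of order two~\cite{jm,os}. This gives item~2.

Let $p\in E$ and $\zeta=z-p$. As $\g$ is single-valued, (\ref{weier}) shows that
near $p$ we have $\g=c/\zeta+\eta$ or $\g=c/\overline{\zeta}+\eta$, where
$c\neq0$ and $\eta$ is smooth. So $1/\g$ equals $\zeta/(c+\zeta\eta)$ or
$\overline\zeta/(c+\overline\zeta\eta)$, which is smooth and has non-zero
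$s$-derivative at $p$. Off $E$ we have $\g_s\neq0$ because $\g_s$ is the
$s$-derivative of an immersion. Finally, $\g(t,\cdot)$ is injective because $M$
is embedded and at most one point of $E$ has height~$t$.
\end{proof}

On $\cC-E$, write $g=e^{\omega}\nu$ with $\omega$ real and $|\nu|=1$. By
(\ref{weier}) and the definition of $g$,
\begin{equation}
\label{frame}
\g_t=-\nu\sinh\omega,\qquad \g_s=-i\nu\cosh\omega,\qquad
N=\frac{(\nu,\,\sinh\omega)}{\cosh\omega}.
\end{equation}
The induced metric is $\cosh^2\!\omega\,|dz|^2$. The functions $\g$, $\omega$
and (locally) $\arg g$ are harmonic.

\section{The conformal angle of the horizontal sections.}
\label{secangle}

\subsection{Definition.}

For $(t,a,b)\in\R^3$ off the {\it diagonal} $\{a-b\in2\pi\Z\}$, put
\begin{equation}
\label{Q}
Q(t,a,b)=\frac{\g_s(t,a)\,\g_s(t,b)}{\bigl(\g(t,a)-\g(t,b)\bigr)^2}.
\end{equation}
A M\"obius transformation $T$ satisfies $T'(x)T'(y)(x-y)^2=(T(x)-T(y))^2$, so
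$Q$ does not change if $\g$ is replaced by $T\circ\g$. To study $Q$ near a given
point we may therefore assume that $\g(t,a)$ and $\g(t,b)$ are finite. Item~3 of
Lemma~\ref{model} then shows that $Q$ is smooth and non-zero everywhere off the
diagonal, including the points where $t+ia$ or $t+ib$ lies in $E$. Near $a=b$,
\[
\g(t,a)-\g(t,b)=(a-b)\int_0^1\g_s\bigl(t,b+r(a-b)\bigr)\,dr .
\]
Hence $\widetilde Q=4\sin^2(\frac{a-b}{2})\,Q$, which is $2\pi$-periodic in $a$
and in $b$, extends to a smooth function $\R^3\to\C-\{0\}$ with value $1$ on the
diagonal.

\begin{definition}
The {\it conformal angle} is the smooth argument $\theta\colon\R^3\to\R$ of
$\widetilde Q$ that vanishes on the plane $\{a=b\}$.
\end{definition}

\begin{lemma}
\label{periodic}
The function $\theta$ is $2\pi$-periodic in $a$ and in $b$. In particular, it
vanishes on the whole diagonal.
\end{lemma}

\begin{proof}
Two continuous arguments of $\widetilde Q$ differ by a constant. Since
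$\widetilde Q$ is symmetric in $a$ and $b$, so is $\theta$. Since $\widetilde Q$
is periodic, adding $2\pi$ to $a$ changes $\theta$ by a constant $c$, and by
symmetry adding $2\pi$ to $b$ has the same effect. Then
$0=\theta(t,2\pi,2\pi)-\theta(t,0,0)=2c$.
\end{proof}

We can thus define
\[
m(t)=\max_{a,b}|\theta(t,a,b)|.
\]

\subsection{Two equations for the conformal angle.}

The subscripts $1$ and $2$ will denote evaluation at $t+ia$ and at $t+ib$. Let
\[
L_\pm=\partial_t^2+(\partial_a\pm\partial_b)^2 .
\]

\begin{proposition}
\label{pde}
Off the diagonal,
\begin{equation}
\label{eq}
L_+\theta=-q_+\sin\theta,\qquad L_-\theta=q_-\sin\theta,
\end{equation}
where $q_\pm=2\,|N_1\mp N_2|^2\,|Q|$ are continuous and non-negative.
\end{proposition}

\begin{proof}
By continuity, we may assume that $t+ia$ and $t+ib$ are not in $E$. Let
$D=\g_1-\g_2$, so that $Q=-D_aD_b/D^2$. By (\ref{frame}),
\[
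D_t=\nu_2\sinh\omega_2-\nu_1\sinh\omega_1,\qquad
D_a=-i\nu_1\cosh\omega_1,\qquad D_b=i\nu_2\cosh\omega_2 .
\]
Using $\nu_1^2+\nu_2^2=2\nu_1\nu_2\,\Re(\nu_1\overline{\nu_2})$ and the formula
for $N$ in (\ref{frame}), we find
\begin{align*}
D_t^2+D_a^2+D_b^2&=-\nu_1^2-\nu_2^2-2\nu_1\nu_2\sinh\omega_1\sinh\omega_2\\
&=-2\nu_1\nu_2\bigl(\Re(\nu_1\overline{\nu_2})+\sinh\omega_1\sinh\omega_2\bigr)\\
&=-2\langle N_1,N_2\rangle\,D_aD_b .
\end{align*}
Adding $\pm2D_aD_b$ to both sides gives
\[
D_t^2+(D_a\pm D_b)^2=\pm|N_1\mp N_2|^2D_aD_b .
\]
Both operators $L_\pm$ annihilate $f_1$ and $f_2$ whenever $f$ is harmonic. In
particular $L_\pm D=0$, and so for a local branch of the logarithm,
\[
L_\pm\log D=-\frac{D_t^2+(D_a\pm D_b)^2}{D^2}=\pm|N_1\mp N_2|^2\,Q .
\]
By (\ref{frame}) and (\ref{Q}), locally
$\theta=\arg g_1+\arg g_2-2\,\Im\log D+\mbox{constant}$. As $\arg g$ is
harmonic, $L_\pm\theta=\mp2|N_1\mp N_2|^2\,\Im Q$. Since
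$\Im Q=|Q|\sin\theta$, this is (\ref{eq}).
\end{proof}

\begin{remark}
\label{shiff}
This remark is not used later. If $k$ is the curvature of the horizontal
sections and $S=\cosh\omega\;\partial_sk$ is the Shiffman function, then
$\theta=\frac16S\,(b-a)^2+O(|b-a|^3)$. As $b\to a$, the first equation
in~(\ref{eq}) becomes the Jacobi equation $\Delta S+|\nabla N|^2S=0$, whose
zeroth order term has the wrong sign for the maximum principle. The second
equation has the favorable sign, but its leading term is a trivial identity. So
it is lost when one works with $S$ alone.
\end{remark}

\subsection{A bound by the total curvature of the section.}

If no point of $E$ has height $t$, then $\g(t,\cdot)$ is a Jordan curve in $\C$.
By (\ref{frame}), its total absolute curvature is
\[
\kappa(t)=\int_0^{2\pi}|\partial_s\arg g(t+is)|\,ds .
\]
The next lemma rests on the classical fact, which goes back to Radon~\cite{ra},
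that a chord turns no more than the tangent does.

\begin{lemma}
\label{radon}
At every such height, $m(t)\leq3\kappa(t)$.
\end{lemma}

\begin{proof}
Fix $t$ and $a$. For $b\in[a,a+2\pi)$, let $\tau(b)$ and $\psi(b)$ be smooth
arguments of $\g_s(t,b)$ and of $(\g(t,b)-\g(t,a))/(b-a)$, with
$\psi(a)=\tau(a)$. Then $\theta(t,a,b)=\tau(a)+\tau(b)-2\psi(b)$, and for $b>a$,
\[
\psi'(b)=\frac{|\g_s(t,b)|}{|\g(t,b)-\g(t,a)|}\,\sin\bigl(\tau(b)-\psi(b)\bigr).
\]
The function $f=\mbox{dist}(\tau-\psi,2\pi\Z)$ is locally Lipschitz and
non-negative, and $f(a)=0$. Where $\sin(\tau-\psi)\neq0$, we have
$f'=\mbox{sign}(\psi')\,(\tau'-\psi')$. Where $\sin(\tau-\psi)=0$, we have
$\psi'=0$, so $f'\leq|\tau'|$ if $f'$ exists. Thus $f'\leq|\tau'|-|\psi'|$ almost
everywhere. Integration gives $\int_a^b|\psi'|\leq\int_a^b|\tau'|\leq\kappa(t)$,
and therefore $|\theta(t,a,b)|\leq\int_a^b|\tau'-2\psi'|\leq3\kappa(t)$.
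\end{proof}

\section{A maximum principle for the conformal angle.}
\label{secmax}

Note that $-\theta$ also satisfies (\ref{eq}), with the same coefficients $q_\pm$.

\begin{proposition}
\label{convex}
The function $m\colon\R\to[0,\infty)$ is convex.
\end{proposition}

\begin{proof}
Let $t_0<t_1$, and let $\ell$ be the affine function that agrees with $m$ at
$t_0$ and $t_1$. For $u=\theta$ or $u=-\theta$ and for $\ve>0$, consider
\[
w=u-\ell(t)-\ve(t-t_0)(t_1-t)
\]
on the compact set $[t_0,t_1]\times(\R/2\pi\Z)^2$. We have $w\leq0$ at $t=t_0$,
at $t=t_1$ and on the diagonal. So a positive maximum of $w$ would occur at an
interior point off the diagonal. There the Hessian of $w$ is negative
semidefinite, and hence $L_\pm u=L_\pm w-2\ve<0$ for both signs. This is
impossible, because $L_+u\cdot L_-u\leq0$ by (\ref{eq}). Thus $w\leq0$, and
letting $\ve\to0$ gives $m\leq\ell$ on $[t_0,t_1]$.
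\end{proof}

\begin{proposition}
\label{strong}
If $m$ is constant, then $\theta\equiv0$.
\end{proposition}

\begin{proof}
Suppose that $m\equiv\mu>0$. For $u=\theta$ or $u=-\theta$, we have $u\leq\mu$
on $\R^3$, with equality at some point $(t_0,a_0,b_0)$. By Lemma~\ref{periodic}
we may assume that $\sigma=b_0-a_0$ lies in $(0,2\pi)$. We apply the strong
maximum principle (Theorem~3.5 of~\cite{gt}) on one of two planes through this
point.

\vspace{.1cm}\noindent{\it Case 1: $\sin\mu\geq0$.}
Let $v(x,y)=u(t_0+x,a_0+y,b_0-y)$ on the strip $\{0<\sigma-2y<2\pi\}$. Since
$\sin v\geq\sin\mu-(\mu-v)\geq v-\mu$, the second equation in (\ref{eq}) gives
\[
\Delta(v-\mu)=q_-\sin v\geq q_-(v-\mu).
\]
Here $q_-$ is non-negative and locally bounded, and $v-\mu\leq0$ vanishes at the
origin. Hence $v\equiv\mu$ on the strip. But $v$ tends to $0$ at the boundary of
the strip, which corresponds to the diagonal. This is a contradiction.

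\vspace{.1cm}\noindent{\it Case 2: $\sin\mu<0$.}
Let $v(x,y)=u(t_0+x,a_0+y,b_0+y)$. On a small disk around the origin we have
$\sin v<0$, and the first equation in (\ref{eq}) gives
$\Delta v=-q_+\sin v\geq0$. So $v\equiv\mu$ on this disk, and therefore
$q_+\equiv0$ there. This means that $g(z+i\sigma)=g(z)$ for $z$ in an open set,
and hence for all $z\in\cC$. Then $E=g^{-1}(\{0,\infty\})$ contains two distinct
points at the same height, contrary to Lemma~\ref{model}.
\end{proof}

\section{The proofs of Theorems~\ref{main} and~\ref{class}.}
\label{secproof}

The curvature bound is needed only in the following lemma.

\begin{lemma}
\label{levels}
We have $\liminf_{t\to+\infty}\kappa(t)<\infty$ and
$\liminf_{t\to-\infty}\kappa(t)<\infty$.
\end{lemma}

\begin{proof}
Let $\nabla$ and $\Delta$ refer to the flat metric of $\cC$. Since $\omega$ is
harmonic and the third component of $N$ is $N_3=\tanh\omega$,
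\[
-K=\frac{\Delta\log\cosh\omega}{\cosh^2\omega}
=\frac{|\nabla\omega|^2}{\cosh^4\omega}=|\nabla N_3|^2 .
\]
By item~3 of Theorem~\ref{known}, $N_3$ is Lipschitz on $\cC$. So there is $r>0$
such that on every disk of radius $r$, either $N_3\leq\frac12$ throughout or
$N_3\geq-\frac12$ throughout. On such a disk, $g$ or $1/g$ is bounded by
$\sqrt3$. By Montel's theorem, the translates of $g$ form a normal family of
meromorphic functions on $\cC$.

By (\ref{frame}), the winding number of $g$ along a circle $\{\Re z=t\}$ that
misses $E$ is the turning number of the Jordan curve $\g(t,\cdot)$, which is
$\pm1$. By the argument principle, it jumps by $2$ at the height of a zero of $g$
and by $-2$ at the height of a pole. Hence zeros and poles alternate, and there
are points $z_n\in\cC$ with $|g(z_n)|=1$ and $\Re z_n\to+\infty$.

After passing to a subsequence, $g(z+z_n)$ converges locally uniformly to a
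meromorphic function $g_\infty$ with $|g_\infty(0)|=1$. The zeros and poles of
$g_\infty$ are therefore discrete, and we can choose a circle $\{\Re z=c\}$ that
avoids them. On this circle $(g'/g)(z+z_n)$ converges uniformly to
$g_\infty'/g_\infty$. Since $|\partial_s\arg g|\leq|g'/g|$, the numbers
$\kappa(c+\Re z_n)$ are defined and bounded for large $n$. The same argument
applies as $t\to-\infty$.
\end{proof}

\begin{proof}[Proof of Assertion~\ref{ass}]
By Lemmas~\ref{radon} and~\ref{levels}, $m$ is bounded along a sequence tending
to $+\infty$ and along a sequence tending to $-\infty$. As $m$ is convex by
Proposition~\ref{convex}, it is bounded on $\R$ and hence constant.
Proposition~\ref{strong} gives $\theta\equiv0$, that is, $Q>0$.

Let $t$ be the height of a compact section, and fix $a$. The curve
\[
\beta(b)=\frac{1}{\g(t,b)-\g(t,a)},\qquad a<b<a+2\pi,
\]
has velocity $\beta'(b)=-Q(t,a,b)/\g_s(t,a)$, whose direction does not depend on
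$b$. So $\beta$ lies on a straight line. The Jordan curve $\g(t,\cdot)\subset\C$
is then contained in a M\"obius image of this line, and so it is a circle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Assertion~\ref{ass}, the part of $M$ between the heights of two consecutive
points of $E$ is an annulus foliated by horizontal circles. By
Theorem~\ref{riemann}, it lies in a surface $\Sigma$ that is a catenoid or is
similar to some $\cR_h$. Both $M$ and $\Sigma$ are connected, properly embedded
and real analytic, and they share an open subset, so $M=\Sigma$. A catenoid has
only two ends, and therefore $M$ is similar to $\cR_h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
A properly embedded minimal planar domain with one end is simply connected, and
is a plane or a helicoid by~\cite{mr}. If it has a finite number of ends greater
than one, then it has finite total curvature by~\cite{col}, and is a catenoid
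by~\cite{lr}. The remaining case is Theorem~\ref{main}.
\end{proof}

\end{document}
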